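\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\A}{\mathcal{A}}
\newcommand{\la}{\lessapprox}

\begin{document}
\title[One-component criteria at the invariant scaling]{Scaling-invariant regularity criteria and Type I bounds for the 3D Navier-Stokes equations involving one velocity field component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that one velocity component controls the scaled energy of a suitable weak solution to the three-dimensional Navier-Stokes equations. In particular, a bound $|u_3|\le M/|x|$, with $M$ arbitrarily large, implies $|u|\le C(M)/|x|$ near the origin, and it implies regularity when $M$ is below an absolute constant. We also obtain a one-component $\varepsilon$-regularity theorem, and a one-component weighted Serrin criterion at the exact scaling for large exponents. Nothing is assumed about the other components, about derivatives, or about summability over scales. The proof rests on a virial identity in which the time derivative falls on $u_3$ alone.

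\vspace{5mm}

\textbf{Keywords: Navier-Stokes equations, regularity criteria, one component, Type I singularity}
\end{abstract}
\maketitle
\footnote{2020MSC : 35B65, 35Q30, 76D05}

\section{Introduction}

This paper concerns the three-dimensional Navier-Stokes equations (NSE)
\begin{subequations}\label{NS}
\begin{align}
&\partial_t u+(u\cdot\nabla)u+\nabla\pi=\Delta u,\\
&\nabla\cdot u=0,
\end{align}
\end{subequations}
for a velocity $u=(u_1,u_2,u_3)$ and a pressure $\pi$. The equations are invariant under
\begin{equation}\label{scaling}
u_\lambda(x,t)=\lambda u(\lambda x,\lambda^2t),\qquad \pi_\lambda(x,t)=\lambda^2\pi(\lambda x,\lambda^2t),
\end{equation}
and a Leray-Hopf solution is regular if it satisfies the invariant condition
\begin{equation}\label{serrin}
u\in L^q_tL^p_x,\qquad \frac2q+\frac3p=1,\qquad 3\le p\le\infty
\end{equation}
(see \cite{Se,ESS}). A central aim of component reduction theory is to show that it is enough to control $u_3$ at this same scaling.

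Neustupa and Penel \cite{NP} treated bounded $u_3$. The works \cite{KZ,CT,ZP} reached $u_3\in L^q_tL^p_x$ with $\frac2q+\frac3p\le\frac34+\frac1{2p}$, $p>\frac{10}3$. Yamazaki \cite{Y}, whose paper is our starting point, carried this method to two components in four dimensions, again at a positive distance from the invariant scaling. Chae and Wolf \cite{CW} then covered the whole range $\frac2q+\frac3p<1$.

At the invariant scaling, two kinds of results are known. The first kind assumes derivatives, as in $u_3\in L^q_t\dot H^{\frac12+\frac2q}_x$, $2\le q<\infty$ \cite{CZ,HLLZ}. See \cite{GXZ,LYZ} for Besov refinements, and \cite{CGZ} for $q=\infty$, where a logarithm is lost. The second kind requires the scaled size of $u_3$ to be summable over dyadic scales. This is the role of the Lorentz space in the condition $u_3\in L^{q,1}_tL^p_x$ of Wang, Wu and Zhang \cite{WWZ}, and of a factor $|\log r|^{\beta}$, $\beta>1$, in the local criterion of \cite{CW}.

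The local theory of \cite{CKN} shows what is missing. Let $B_r$ be the ball of radius $r$ about the origin, let $Q_r=B_r\times(-r^2,0)$, and set
\begin{equation*}
\A(r)=\frac1r\esssup_{-r^2<t<0}\int_{B_r}|u|^2+\frac1r\int_{Q_r}|\nabla u|^2+r^{-\frac43}\|\pi\|_{L^{3/2}(Q_r)}.
\end{equation*}
The origin is \emph{regular} if $u\in L^\infty(Q_r)$ for some $r>0$. We say that a singularity there is of \emph{Type I} if $\A(r)$ stays bounded as $r\to0$. Once the whole velocity obeys a Type I bound, scaled smallness of $u_3$ implies regularity \cite{KRZ,BK,KN}. Moreover, $\A$ is bounded as soon as one of several scaled norms of the whole velocity is \cite{Sg}. The problem is to bound $\A$ in terms of $u_3$.

The obstacle is the following. Consider, as in \cite{CW}, the scaled energy $K$ of a thin horizontal slab. Its flux through the faces of the slab contains a factor $u_3$, but the known estimate of this flux is linear in $K$. Each halving of the scale may therefore multiply $K$ by $1+Ca$, where $a$ is the scaled size of $u_3$. The product of these factors diverges unless the sizes are summable.

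Our first observation is that the flux is in fact sublinear. Test \eqref{NS} with a field $X=\curl\curl(\Psi e_3)$. The pressure disappears, and $\int u\cdot X$ depends only on $u_3$. Where $\partial_3\Psi$ is convex in $(x_1,x_2)$, the quadratic term controls $u_1$ and $u_2$. The resulting identity compares the slab with a distant layer, in which the vertical vorticity can be estimated. It shows that energy $K\gg1$ in a unit slab must be spread over a radius of at least about $K^{1/3}$. If $|u_3|\lesssim1/|x|$, the flux is then only about $K^{2/3}$.

The second observation is that the dissipation must consequently be about $K^{2/3}$ or less at most scales. We show that a flow with so little dissipation cannot carry its energy inward from the radius $K^{1/3}$ in the time that remains. Hence large scaled energy decays.

To state the results, we fix a large absolute constant $p_0$, determined in Section 3, and define the scaled quantity
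\begin{equation*}
m(r)=\left(\frac1{|Q_r|}\int_{Q_r}\big(|x|\,|u_3|\big)^{p_0}\right)^{1/p_0}.
\end{equation*}
In all four theorems, $(u,\pi)$ is a suitable weak solution of \eqref{NS} in $Q_1$.

\begin{theorem}\label{T1}
There is an absolute constant $c$ such that
\begin{equation}\label{main1}
\A(r)\le c\Big(1+\A(1)+\sup_{r\le s\le1}m(s)\Big)^c,\qquad 0<r\le1,
\end{equation}
and
\begin{equation}\label{main2}
\limsup_{r\to0}\A(r)\le c\Big(1+\limsup_{r\to0}m(r)\Big)^c.
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
There is an absolute constant $\varepsilon_0>0$ such that the origin is regular whenever
\begin{equation*}
\limsup_{r\to0}m(r)\le\varepsilon_0.
\end{equation*}
The origin is also regular if $\limsup_{r\to0}m(r)<\infty$ and $\liminf_{r\to0}r^{-4}\int_{Q_r}|u_3|=0$.
\end{theorem}

\begin{theorem}\label{T3}
The origin is regular if, for some $p_0\le q<\infty$ and $p_0\le p\le\infty$,
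\begin{equation}\label{weighted}
|x|^\alpha u_3\in L^q(-1,0;L^p(B_1)),\qquad \frac2q+\frac3p=1-\alpha.
\end{equation}
\end{theorem}

\begin{theorem}\label{T4}
Suppose that $|u_3(x,t)|\le M/|x|$ a.e. in $Q_1$.
\begin{enumerate}
\item There is $r>0$ such that $|u(x,t)|\le C(M)/|x|$ a.e. in $Q_r$, where $C(M)$ depends only on $M$. The same holds with $|x|+\sqrt{-t}$ in place of $|x|$ in both the hypothesis and the conclusion.
\item The origin is regular if $M\le\varepsilon_0$. For any $M$, it is regular if $u_3\in L^q_tL^p_x(Q_1)$ with $\frac2q+\frac3p=1$, $3<p\le\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By rotation, $u_3$ may be replaced by the component along any fixed direction. Thus $\limsup_{r\to0}m(r)>\varepsilon_0$ for every component at a singular point. If the singularity is not of Type I, then $m$ is unbounded for every component.
\item Let $R=|x|+\sqrt{-t}$. Near the origin, $R^{-1}|\log R|^{-\beta}$ meets the conditions of \cite{CW,WWZ} only for $\beta>1$. As a majorant of $|u_3|$, it is admissible in Theorem \ref{T2} for every $\beta>0$, and so is $\varepsilon_0R^{-1}$. The constant $\varepsilon_0$ does not depend on the solution, in contrast with \cite{KRZ,KN}. In Theorem \ref{T4}(2), a Type I bound is required of $u_3$ alone, whereas \cite{BK} requires one of $u$.
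\item Weighted conditions such as \eqref{weighted} were studied for the whole velocity in \cite{Z}. Since $p_0$ is large, our $\alpha$ is close to $1$. We do not settle the unweighted problem, that is, \eqref{serrin} for $u_3$ alone. Our hypotheses are centered at the point under study, and they neither imply nor follow from that of \cite{WWZ}.
\item The one-dimensional backward heat kernel in Section 3.4 is taken from \cite{CW}. The use of the vertical vorticity and of the horizontal div-curl system follows \cite{NP,CZ}. Testing with the gradient of a convex function is the classical virial, or Morawetz, device; a related identity is used in \cite{SS} under a one-sided bound on the pressure.
\end{enumerate}
\end{remark}

Section 2 contains notation and the results that we quote. Theorem \ref{T1} is proved in Section 3, and the other theorems are deduced from it in Section 4. We end with some comments on what remains open.

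\section{Preliminaries}

We write $x=(y,z)\in\mathbb R^2\times\mathbb R$ and $u=(v,w)$, so that $w=u_3$. The disc in $\mathbb R^2$ with center $y_0$ and radius $\rho$ is $D_\rho(y_0)$. The notation $A\lesssim B$ means $A\le CB$ with $C$ absolute, and $A\approx B$ means $A\lesssim B\lesssim A$. We fix a smooth nonincreasing function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix a mollifier $0\le\vartheta\in C_c^\infty(B_1)$ with $\int\vartheta=1$.

A \emph{suitable weak solution} in $Q_1$ is a distributional solution with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x(Q_1)$ and $\pi\in L^{3/2}(Q_1)$ such that, for a.e. $t_1<t_2$,
\begin{equation}\label{LEI}
\Big[\int|u|^2\phi\Big]_{t_1}^{t_2}+2\int_{t_1}^{t_2}\!\!\int|\nabla u|^2\phi\le\int_{t_1}^{t_2}\!\!\int|u|^2(\partial_t+\Delta)\phi+(|u|^2+2\pi)u\cdot\nabla\phi
\end{equation}
for smooth $\phi\ge0$ with compact spatial support in $B_1$. By approximation, Lipschitz dependence on $t$ is allowed.

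For $0<h\le1$ and $\rho\ge h$, we define the slab energy
\begin{equation*}
E(\rho,h)=\frac1h\esssup_{-h^2<t<0}\int_{B_\rho\cap\{|z|<h\}}|u|^2+\frac1h\int_{-h^2}^0\int_{B_\rho\cap\{|z|<h\}}|\nabla u|^2,
\end{equation*}
where we integrate only over the domain of the solution. This quantity is dimensionless under \eqref{scaling}, and $E(\rho,h)\le\A(1)/h$. We also set $\pi^{(r)}=\sum_{i,j}R_iR_j(1_{B_r}u_iu_j)$, where $R_i$ are the Riesz transforms.

We quote two results.

\begin{lemma}[{\cite[Corollary 1.3]{CW}}]\label{LCW}
If a suitable weak solution in $Q_r$ has $w\in L^6(Q_r)$, then the origin is regular.
\end{lemma}

\begin{lemma}[{\cite{L,RS}; see \cite[Section 2]{AB}}]\label{Lcomp}
Let $(u^k,\pi^k)$ be suitable weak solutions bounded in $L^3(Q_1)\times L^{3/2}(Q_1)$. Along a subsequence, $u^k$ converges in $L^3(Q_{1/2})$ to the velocity $u$ of a suitable weak solution. If the origin is regular for $u$, then $\limsup_k\|u^k\|_{L^\infty(Q_r)}<\infty$ along that subsequence for some $r>0$.
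\end{lemma}

They combine as follows (cf. \cite{KRZ}).

\begin{lemma}\label{Lreg}
For every $N$ there is $\delta\in(0,1)$ with the following property. If $\A(1)\le N$ and $w=f+g$, where $\|f\|_{L^6(Q_1)}\le N$ and $\|g\|_{L^1(Q_1)}\le\delta$, then $|u|\le1/\delta$ a.e. in $Q_\delta$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $u^k$ with $\delta=1/k$. The limit in Lemma \ref{Lcomp} has its third component in $L^6$, so it is regular at the origin by Lemma \ref{LCW}. This contradicts $\|u^k\|_{L^\infty(Q_{1/k})}>k$.
\end{proof}

\begin{lemma}\label{Lpres}
Let $0<\theta\le r\le\frac12$ and $r\le s_1\le1$. If $E(s,s)\le K$ for $r\le s\le s_1$, then
\begin{equation*}
\|\pi-\pi^{(r)}\|_{L^{3/2}(-\theta^2,0;L^\infty(B_{3r/4}))}\lesssim\theta^{4/3}r^{-2}K+s_1^{-3}\A(1).
\end{equation*}
\end{lemma}

\begin{proof}
The function $\pi-\pi^{(1)}$ is harmonic in $B_1$, and its $L^{3/2}(Q_1)$-norm is $\lesssim\A(1)$. On $B_{3r/4}\times(-r^2,0)$, summation over dyadic shells gives
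\begin{equation*}
|\pi^{(1)}-\pi^{(r)}|\lesssim\int_{B_1\setminus B_r}|u|^2|x|^{-3}\lesssim r^{-2}K+s_1^{-3}\A(1).\qedhere
\end{equation*}
\end{proof}

Finally, for a planar vector field $f$, the interior div-curl estimate, the embedding $H^1\subset L^6$ and scaling give
\begin{equation}\label{divcurl}
\int_{D_{2\Lambda}(y_0)}\frac{|f|^2}{|y-y_0|}\lesssim\int_{D_{4\Lambda}(y_0)}\Lambda\big(|\curl f|^2+|\dv f|^2\big)+\Lambda^{-1}|f|^2.
\end{equation}

\section{Proof of Theorem \ref{T1}}

Let $\eta=10^{-3}$. Let $\epsilon\in(0,10^{-4})$ be an absolute constant, to be fixed in Section 3.5, and put $p_0=\epsilon^{-2}$. For a large parameter $K$, set
\begin{equation*}
L=K^{1-\epsilon},\qquad H=K^{1/3},\qquad \ell=K^\epsilon.
\end{equation*}
We always assume that $K\ge K_0$, with $K_0=K_0(\epsilon)$ large. We write $A\la B$ if $A\le K^{C\epsilon}B$, where $C$ is absolute and independent of $\epsilon$. This notation absorbs powers of $\ell$ and $\log K$, as well as constants depending on $\epsilon$.

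Call a scale $h\le1/(16L)$ \emph{controlled} if the rescaled solution $(u_h,\pi_h)$, denoted again by $(u,\pi)$, satisfies
\begin{subequations}\label{ctrl}
\begin{align}
&m(8L)\le K^\epsilon,\label{ca}\\
&E(8L,s)\le K\quad\text{for }1\le s\le8L,\label{cb}\\
&\|\pi-\pi^{(8L)}\|_{L^{3/2}(-H^2,0;L^\infty(B_{6L}))}\le K^{-1/2}.\label{cc}
\end{align}
\end{subequations}
Until the end of Section 3.3 we work with such a rescaled solution. We write
\begin{equation*}
\tilde u=1_{B_{8L}}u,\qquad \pi_0=\pi^{(8L)},\qquad \pi_1=\pi-\pi_0,\qquad e=|\tilde u|^2+|\pi_0|.
\end{equation*}
By \eqref{cb} and the Sobolev and Calder\'on-Zygmund inequalities,
\begin{align}
&\|\nabla u\|_{L^2(Q_{8L})}^2+\|u\|_{L^{10/3}(Q_{8L})}^2+\|\pi_0\|_{L^{5/3}(Q_{8L})}\lesssim K^2,\label{crude}\\
&\|\tilde u\|^2_{L^{10/3}_{t,x}}+\|\tilde u\|^2_{L^4_tL^3_x}\la K\quad\text{on }\{|z|<4\ell\}\times(-1,0).\label{slab}
\end{align}

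Condition \eqref{ca} is almost a pointwise bound. Indeed, $g=|x||w|$ has norm at most $K^{2\epsilon}$ in $L^{p_0}(Q_{8L})$. Hence
\begin{equation*}
\int_{Q_{8L}\cap\{g>K^{3\epsilon}\}}g^{20}\le K^{2\epsilon p_0-3\epsilon(p_0-20)}\le K^{-4000}.
\end{equation*}
Put $w^\sharp=|w|1_{\{g>K^{3\epsilon}\}}$. Since $|x|^{-1}\in L^{20/7}_{loc}$, H\"older's inequality gives, on $Q_{8L}$,
\begin{equation}\label{w}
|w|\le\frac{K^{3\epsilon}}{|x|}+w^\sharp,\qquad \|w^\sharp\|_{L^a_tL^b_x}+\|w^\sharp1_{\{|x|>1\}}\|_{L^5_{t,x}}\le K^{-100}
\end{equation}
for $1\le a\le5$ and $1\le b\le\frac52$. By \eqref{cc} and \eqref{crude}, every integral below that contains $w^\sharp$ is at most $K^{-50}$; we call such terms negligible. In particular, if $I\subset(-1,0)$ is an interval of length $\tau\ge1/K$ and $1\le s\le8L$, then
\begin{equation}\label{w2}
\frac1s\int_I\int_{B_{8L}\cap\{|z|<s\}}w^2\la\tau,\qquad \frac1s\int_I\int_{B_{8L}\cap\{|z|<s\}}|w||v|\la\tau K^{1/2}.
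\end{equation}

\subsection{Vorticity estimate in a distant layer}

Let $\omega=\partial_1u_2-\partial_2u_1$ and $T=\{|y|<4L,\ H<z<2H\}$. Let $T'$ be the $1$-neighborhood of $T$.

\begin{proposition}\label{Pvort}
For $-1<t<0$,
\begin{equation*}
\int_{T'}\min\{\omega^2,K^3|\omega|\}\,dx\la K/H.
\end{equation*}
\end{proposition}

\begin{proof}
Take a cutoff $0\le\chi\le1$ equal to $1$ on $T'\times(-1,0)$ and supported in $\{|y|<5L,\ H/2<z<3H,\ t>-H^2\}$, with
\begin{equation*}
|\nabla_y\chi|\lesssim L^{-1},\qquad |\partial_z\chi|\lesssim H^{-1},\qquad |\partial_t\chi|+|\nabla^2\chi|\lesssim H^{-2}.
\end{equation*}
All norms in this proof are taken over that region. There $w\in L^6$, so by Lemma \ref{LCW} and interior regularity, $u$ and its spatial derivatives are locally bounded for $t<0$. This justifies the computations below. By \eqref{cb},
\begin{equation}\label{layer}
\sup_t\|u\|_{L^2_x}^2+\|\nabla u\|_{L^2_{t,x}}^2\le3HK.
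\end{equation}

Let $\lambda=2K^{3\epsilon}/H$ and $G=\operatorname{sgn}(w)(|w|-\lambda)_+$, so that $|G|\le w^\sharp$ and $|w-G|\le\lambda$. The interior estimate for $\Delta\pi=-\dv(u\cdot\nabla u)$ in $B_{6L}$, together with \eqref{cc} and \eqref{crude}, gives $\|\nabla\pi\|_{L^{5/4}_{t,x}}\lesssim K^2$. Multiplying the equation of $w$ by $G\chi^2$, we obtain
\begin{equation}\label{G}
\iint|\nabla G|^2\chi^2\lesssim\iint G^2(1+|u|)+|\nabla\pi||G|\le K^{-90}.
\end{equation}

The vorticity equation can be written as
\begin{equation}\label{vort}
(\partial_t+u\cdot\nabla-\Delta)\omega=\dv\big((w-G)\curl u\big)+\curl u\cdot\nabla G.
\end{equation}
Define $\beta$ by $\beta(0)=\beta'(0)=0$ and $\beta''(s)=(1+|s|/K^3)^{-4/3}$, and let $b(s)=\int_0^s\sqrt{\beta''}$. Then
\begin{gather*}
\beta(s)\approx\min\{s^2,K^3|s|\},\qquad |\beta'(s)|\le\min\{|s|,3K^3\},\\
|b(s)|\le|s|,\qquad \beta(s)\lesssim|s|^{1/2}|b(s)|^{3/2}.
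\end{gather*}
Multiply \eqref{vort} by $\beta'(\omega)\chi^4$ and integrate by parts. With $f=b(\omega)\chi^2$, Young's inequality gives, for an absolute $c_1>0$,
\begin{align*}
\frac{d}{dt}\int\beta(\omega)\chi^4+c_1\|\nabla f\|_{L^2}^2\lesssim{}&\lambda^2\|\nabla u\|_{L^2}^2+L^{-1}\int|v||\omega|^{1/2}|f|^{3/2}\\
&+K^3\int|\nabla u|\big(|G|+\chi|\nabla G|\big).
\end{align*}
The middle term comes from the horizontal transport of the cutoff. For any $\theta>0$ it is at most
\begin{equation*}
L^{-1}\|v\|_{L^2}\|\omega\|_{L^2}^{1/2}\|f\|_{L^6}^{3/2}\le\theta\|\nabla f\|_{L^2}^2+C_\theta L^{-4}(HK)^2\|\omega\|_{L^2}^2,
\end{equation*}
and $L^{-4}(HK)^2\le H^{-2}$. The time integral of the last term is at most $1$, by \eqref{w}, \eqref{layer} and \eqref{G}. We absorb $\|\nabla f\|_{L^2}^2$ and integrate in time to get $\int\beta(\omega)\chi^4\la H^{-2}\cdot HK$.
\end{proof}

In the next three propositions, $I\subset(-1,0)$ is an interval of length $\tau\ge1/K$, and
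\begin{equation*}
\Lambda=(K\tau)^{1/3}\in[1,H],\qquad |y_0|\le3L.
\end{equation*}
Note that $K\tau/\Lambda=\Lambda^2$.

\begin{proposition}\label{Player}
We have
\begin{equation*}
\frac1H\int_I\int_H^{2H}\int_{D_{2\Lambda}(y_0)}\frac{|v|^2}{1+|y-y_0|}\,dy\,dz\,dt\la\Lambda^2.
\end{equation*}
\end{proposition}

\begin{proof}
Let the superscript $\kappa$ denote mollification in $x$ at the scale $\kappa=\Lambda K^{-1/2}\in[K^{-1/2},1]$. By \eqref{layer},
\begin{equation*}
H^{-1}\int_I\int_T|v-v^\kappa|^2\lesssim\kappa^2K=\Lambda^2.
\end{equation*}
Split $\omega$ at the level $K^3$. Proposition \ref{Pvort} gives
\begin{equation*}
\int_T|\omega^\kappa|^2\la K/H+\kappa^{-3}K^{-4}\lesssim K/H.
\end{equation*}
Since $\dv_yv^\kappa=-\partial_zw^\kappa$, \eqref{w} gives
\begin{equation*}
\frac1H\int_I\int_H^{2H}\int_{D_{4\Lambda}(y_0)}|\dv_yv^\kappa|^2\la\frac{\tau\Lambda^2}{\kappa^2H^2}=\frac{\tau K}{H^2}.
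\end{equation*}
Now apply \eqref{divcurl} to $v^\kappa$ for each $(z,t)$. Its contribution is $\la\Lambda\tau KH^{-2}+\tau K/\Lambda\le2\Lambda^2$.
\end{proof}

\subsection{Virial estimate}

The next proposition is the heart of the proof.

\begin{proposition}\label{Pvir}
For $1\le s\le\rho$,
\begin{equation*}
\int_I\int_{D_\rho(y_0)\times(-s,s)}|\tilde u|^2\la s\rho\,(K\tau)^{2/3}.
\end{equation*}
\end{proposition}

\begin{proof}
By \eqref{cb}, the left side is at most $sK\tau$, so we may assume that $\rho\le\Lambda$. By \eqref{w2}, it suffices to estimate $v$.

Let $r=|y-y_0|$. Let $\psi(y)$ be the function of $r$ that vanishes for $r\ge2\Lambda$ and satisfies
\begin{equation*}
\partial_r\psi=\zeta(r/\Lambda)\frac{r}{\sqrt{\rho^2+r^2}}.
\end{equation*}
Then $|\psi|\le2\Lambda$ and $|\nabla^k\psi|\lesssim(\rho+r)^{1-k}$ for $1\le k\le4$. For $r\le\Lambda$, the eigenvalues of $\nabla^2\psi$ are $\rho^2(\rho^2+r^2)^{-3/2}$ and $(\rho^2+r^2)^{-1/2}$. They are positive, and they are $\gtrsim1/\rho$ when $r\le\rho$.

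Choose smooth probability densities $\varphi$ and $\bar\varphi$ on $\mathbb R$ by rescaling fixed bumps. We take $\varphi$ supported in $(-2s,2s)$ with $\varphi\gtrsim1/s$ on $(-s,s)$, and $\bar\varphi$ supported in $(H,2H)$. Put $\Xi(z)=\int_{-\infty}^z(\varphi-\bar\varphi)$. Then
\begin{equation}\label{Xi}
|\Xi|\le1_{\{|z|<2H\}},\qquad |\Xi^{(k)}|\lesssim s^{-1}1_{\{|z|<2s\}}+H^{-1}1_{\{|z|<2H\}},\quad 1\le k\le4.
\end{equation}
Set $\Psi=\Xi(z)\psi(y)$ and
\begin{equation*}
X=\nabla\partial_z\Psi-(\Delta\Psi)e_3=(\Xi'\nabla\psi,\,-\Xi\Delta\psi).
\end{equation*}
This field is smooth, divergence free and supported in $B_{4L}$. Since $\nabla\cdot u=0$,
\begin{equation*}
\int u\cdot X=-\int w\Delta\Psi,\qquad \int u\cdot\Delta X=-\int w\Delta^2\Psi.
\end{equation*}
Testing \eqref{NS} with $X$ therefore gives, for a.e. $t_1<t_2$,
\begin{align}
\int_{t_1}^{t_2}\!\!\int(\varphi-\bar\varphi)\,v\cdot(\nabla^2\psi)v={}&-\Big[\int w\Delta\Psi\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int w\Delta^2\Psi\label{virial}\\
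&+\int_{t_1}^{t_2}\!\!\int\Xi'w^2\Delta\psi-\Xi''w\,v\cdot\nabla\psi+\Xi\,w\,v\cdot\nabla\Delta\psi.\nonumber
\end{align}
Every term on the right contains $w$.

By \eqref{w}, we can choose $t_1,t_2\in I$ within $K^{-2}$ of the two endpoints of $I$ so that $\int w^\sharp|\Delta\Psi|\,dx\le1$ at both times. We have $\int_{D_{2\Lambda}(y_0)}|y|^{-1}dy\lesssim\Lambda$ and $|x|^{-1}\le|y|^{-\epsilon}|z|^{\epsilon-1}$. Together with \eqref{Xi}, these give
\begin{equation*}
\int\frac{|\Delta\Psi|+|\Delta^2\Psi|}{|x|}\lesssim\Lambda^2+\int_{|z|<2H}\int_{D_{2\Lambda}(y_0)}\frac{dy\,dz}{|x|(1+r)}\la\Lambda^2.
\end{equation*}
So the terms of \eqref{virial} that are linear in $u$ are $\la\Lambda^2$.

By \eqref{w2} and \eqref{Xi}, the terms with $\Xi'$ and $\Xi''$ in the second line are $\la\tau K^{1/2}$. So is the part of the last term over $\{|z|<1\}$. On a dyadic layer $s'\le|z|<2s'$ with $1\le s'\le2H$, we have $|w|\le K^{3\epsilon}/s'+w^\sharp$. Since $\|\nabla\Delta\psi\|_{L^2(\mathbb R^2)}\lesssim1$, this layer contributes
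\begin{equation*}
\la\tau\,(s')^{-1}(s'K)^{1/2}(s')^{1/2}=\tau K^{1/2}.
\end{equation*}
There are $O(\log K)$ layers and $\tau K^{1/2}\le\Lambda^2$. Hence the right side of \eqref{virial} is $\la\Lambda^2$.

On the left side, the term with $\bar\varphi$ is $\la\Lambda^2$ in absolute value by Proposition \ref{Player}. The term with $\varphi$ over $\{r>\Lambda\}$ is $\lesssim K\tau/\Lambda=\Lambda^2$ in absolute value. What remains has a nonnegative integrand, and so
\begin{equation*}
\frac1{s\rho}\int_{t_1}^{t_2}\int_{D_\rho(y_0)\times(-s,s)}|v|^2\la\Lambda^2.
\end{equation*}
The rest of $I$ contributes at most $2/K$ to this quantity.
\end{proof}

The pressure obeys the same estimate.

\begin{proposition}\label{Ppres}
For $1\le\mu\le4L$,
\begin{equation}\label{morrey}
\int_I\int_{D_\mu(y_0)\times(-2\ell,2\ell)}e\la\mu\,(K\tau)^{2/3}.
\end{equation}
Moreover,
\begin{equation}\label{e32}
\|e\|_{L^2(-1,0;L^{3/2}(\{|z|<2\ell\}))}\la K.
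\end{equation}
\end{proposition}

\begin{proof}
For \eqref{morrey} we may assume that $\mu\ge2\ell$, and only $\pi_0$ needs to be estimated. Let $P=D_\mu(y_0)\times(-2\ell,2\ell)$ and $P'=D_{2\mu}(y_0)\times(-4\ell,4\ell)$. Write $\pi_0=\pi'+\pi''$, where $\pi'$ is generated by $1_{P'}\tilde u_i\tilde u_j$.

Define $a>1$ by $\frac1a=1-\epsilon+\frac{3\epsilon}5$. By the Calder\'on-Zygmund inequality in $L^a$, interpolation, Proposition \ref{Pvir} and \eqref{crude},
\begin{equation*}
\|\pi'\|_{L^1(P\times I)}\la\big\||\tilde u|^2\big\|_{L^a(P'\times I)}\la(\mu\Lambda^2)^{1-\epsilon}K^{2\epsilon}\la\mu\Lambda^2.
\end{equation*}

On $P$ we have $|\pi''(x)|\lesssim\int_{\mathbb R^3\setminus P'}|x-x'|^{-3}|\tilde u(x')|^2dx'$. Consider the integral of the kernel over $y\in D_\mu(y_0)$. It is $\lesssim1/s$ when $|y'-y_0|<2\mu$ and $4\ell\le|z'|\approx s\lesssim\mu$. It is $\lesssim\mu^2s^{-3}$ when $2\mu\le\max\{|y'-y_0|,|z'|\}\approx s$. Summing over dyadic $s$ and using Proposition \ref{Pvir}, we get
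\begin{equation*}
\|\pi''\|_{L^1(P\times I)}\la\sum_{\ell\lesssim s\lesssim\mu}s^{-1}\cdot s\mu\Lambda^2+\sum_{s\gtrsim\mu}\mu^2s^{-3}\cdot s^2\Lambda^2\la\mu\Lambda^2.
\end{equation*}

For \eqref{e32}, the term $|\tilde u|^2$ and the pressure generated in $\{|z'|<4\ell\}$ are covered by \eqref{slab}. Now let $s\ge4\ell$, and fix $t$ and $|z|<2\ell$. By Young's convolution inequality, the pressure generated in $\{s\le|z'|<2s\}$ has $L^{3/2}_y$-norm
\begin{equation*}
\lesssim\|(s+|y|)^{-3}\|_{L^{3/2}(\mathbb R^2)}\,sK\lesssim s^{-2/3}K.
\end{equation*}
This is summable over dyadic $s$.
\end{proof}

\subsection{Horizontal flux estimate}

Now let $I\subset(-1,0)$ be an interval of length $\frac34$. Let $\sigma(t)>0$ be such that $\sigma^2$ decreases linearly from $1$ to $\frac14$ on $I$. Put
\begin{equation}\label{Phi}
\Phi(z,t)=\sigma(t)^{-1}\exp\big(-z^2/(4\sigma(t)^2)\big).
\end{equation}
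For $1\le\rho\le L$, define
\begin{equation*}
\mathcal F(\rho)=\frac1\rho\int_I\int_Ue\,|v|\,\Phi,\qquad U=D_{2\rho}(0)\times(-\ell,\ell).
\end{equation*}
By \eqref{slab} and \eqref{e32}, $\mathcal F(\rho)\la K^{3/2}/\rho$. Thus
\begin{equation}\label{farflux}
\mathcal F(\rho)\la K^{2/3}\qquad\text{if }\rho\ge K^{5/6}.
\end{equation}
When the dissipation is small, the flux remains much smaller than $K$ even slightly below the radius $K^{1/3}$.

\begin{proposition}\label{Pflux}
Suppose that $\mathcal D:=\int_I\int_{B_{L/2}}|\nabla u|^2\Phi\la K^{2/3+\eta}$. Then
\begin{equation*}
\mathcal F(\rho)\la K^{1-\eta}\qquad\text{for }K^{1/3-\eta}\le\rho\le K^{5/6}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\delta=K^{-5\eta}$, and let $\mu_*$ be the largest power of $2$ not exceeding $K^{1/5}/4$. For dyadic $1\le\mu\le\mu_*$, set
\begin{equation*}
V_\mu=v*\vartheta_\mu,\qquad \vartheta_\mu(y,z)=\delta^{-3}\mu^{-2}\vartheta\Big(\frac y{\delta\mu},\frac z\delta\Big),\qquad \tau_\mu=\mu^3K^{-3/5}\le\frac1{64}.
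\end{equation*}
We insert into $\mathcal F(\rho)$ the decomposition
\begin{equation*}
v=(v-V_1)+\sum_{\mu<\mu_*}(V_\mu-V_{2\mu})+V_{\mu_*}.
\end{equation*}
We use two facts. First, $\int_I\int_Ue\la\rho K^{2/3}$ by \eqref{morrey}. Hence any part of $v$ that is pointwise $\la\delta^{-4}K^{3/10}=K^{0.32}$ contributes
\begin{equation}\label{slow}
\la K^{2/3+0.32}\le K^{1-\eta}.
\end{equation}
Second, $\sigma(t)^2\le\frac{17}{16}\sigma(t')^2$ when $|t-t'|\le\frac1{64}$, so that
\begin{equation}\label{gauss}
\Phi(z,t)^2\lesssim\Phi(z',t')\qquad\text{if }|z-z'|\le3,\quad|t-t'|\le\tfrac1{64}.
\end{equation}

\emph{The first and last terms.} For a unit cube $P$ with $1$-neighborhood $P^*$, interpolation between $L^2$ and $L^6$ gives $\|v-V_1\|_{L^3(P)}\lesssim\delta^{1/2}\|\nabla u\|_{L^2(P^*)}$. Summing the squares and using \eqref{gauss}, we get
\begin{equation*}
\|\Phi(v-V_1)\|_{L^2(I;L^3(U))}\lesssim(\delta\mathcal D)^{1/2}.
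\end{equation*}
By \eqref{e32}, the contribution of $v-V_1$ is $\la\rho^{-1}K(\delta\mathcal D)^{1/2}\la K^{1-\eta}$. Also $|V_{\mu_*}|\la(\delta^3\mu_*^2)^{-1/2}K^{1/2}\lesssim\delta^{-4}K^{3/10}$ on $U$, so \eqref{slow} applies to the last term.

\emph{Oscillation in time.} The horizontal momentum equation gives
\begin{equation*}
\partial_tV_\mu=v*\Delta\vartheta_\mu-(v\otimes v+\pi\,\mathrm{Id})*\nabla_y\vartheta_\mu-(wv)*\partial_z\vartheta_\mu.
\end{equation*}
Fix $x\in U$ and a subinterval of $I$ of length $\tau_\mu$. By \eqref{cb}, \eqref{morrey}, \eqref{cc} and \eqref{w2}, the oscillation of $V_\mu(x,\cdot)$ on it is
\begin{align}
&\la\tau_\mu\delta^{-7/2}\mu^{-1}K^{1/2}+\delta^{-4}\mu^{-2}(K\tau_\mu)^{2/3}+\delta^{-1}K^{-1/2}+\delta^{-4}\mu^{-2}\tau_\mu K^{1/2}\label{osc}\\
&\lesssim\delta^{-4}\big(\mu^2K^{-1/10}+K^{4/15}\big)\lesssim\delta^{-4}K^{3/10}.\nonumber
\end{align}

\emph{The middle terms.} Fix $\mu<\mu_*$. Divide $I$ into equal intervals $I'$ with length in $[\tau_\mu/2,\tau_\mu]$. Cover $U$ by grid boxes $P$ of size $\mu\times\mu\times1$, and let $P^*$ be the concentric box with tripled sides. The derivative of $V_\mu$ with respect to $\mu$ is an average of $\delta\nabla_yv$ with bounded coefficients. Hence, by the Cauchy-Schwarz inequality,
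\begin{equation*}
|V_\mu-V_{2\mu}|\lesssim\delta^{-1/2}\|\nabla u(t)\|_{L^2(P^*)}\quad\text{on }P.
\end{equation*}
Average this over $I'$ and use \eqref{osc}. On $(P\cap U)\times I'$ we find
\begin{equation*}
|V_\mu-V_{2\mu}|\la\delta^{-4}K^{3/10}+(\delta\tau_\mu)^{-1/2}\|\nabla u\|_{L^2(P^*\times I')}.
\end{equation*}
The first term is covered by \eqref{slow}. For the second, let $e_{P,I'}=\int_{I'}\int_{P\cap U}e$. By \eqref{morrey},
\begin{equation*}
e_{P,I'}\la\mu(K\tau_\mu)^{2/3}=\tau_\mu K^{13/15},\qquad \sum_{P,I'}e_{P,I'}\la\rho K^{2/3}.
\end{equation*}
By \eqref{gauss} and the Cauchy-Schwarz inequality, the second term contributes
\begin{equation*}
\la\frac1\rho\Big(\frac{\mathcal D}{\delta\tau_\mu}\sum_{P,I'}e_{P,I'}^2\Big)^{1/2}\la\Big(\frac{\mathcal DK^{23/15}}{\delta\rho}\Big)^{1/2}\la K^{\frac{14}{15}+\frac72\eta}\le K^{1-\eta}.
\end{equation*}
There are $O(\log K)$ values of $\mu$, so the proof is complete.
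\end{proof}

\subsection{Slab energy estimate}

We return to the original variables and set
\begin{equation*}
F_K(h)=E(Lh,h),\qquad J=\lceil K^{1/3-\eta}\rceil.
\end{equation*}

\begin{proposition}\label{Pen}
Let $h>0$, $h_j=2^{j+1}h$ and $2\le n\le J$. If $h_0,\dots,h_{n-1}$ are controlled, then
\begin{equation}\label{short}
F_K(h)\lesssim\A(1)/h_{n-1}+K^{1-\eta+C\epsilon}.
\end{equation}
If moreover $n=J$, then
\begin{equation}\label{long}
F_K(h)\la K^{1-\eta}.
\end{equation}
\end{proposition}

\begin{proof}
Define $\Phi$ by \eqref{Phi} with $\sigma(t)=\sqrt{h^2-t}$, so that $(\partial_t+\Delta)\Phi=0$. For a parameter $R_*\in[2Lh,\infty]$, we use in \eqref{LEI} the function
\begin{equation*}
\phi=\Phi\,\zeta(|x|/R(t)),\qquad R(t)=\min\{R_*,L\sigma(t)\}.
\end{equation*}
We have $\phi\gtrsim1/h$ on the set that defines $F_K(h)$. Therefore
\begin{equation}\label{Fphi}
F_K(h)\lesssim\esssup_{-h^2<t<0}\int|u|^2\phi+\int_{-h^2}^0\int|\nabla u|^2\phi.
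\end{equation}
Let $I_j=\{t<0:h_j/2<\sigma(t)<h_j\}$ and $\rho_j=\min\{L,R_*/h_j\}$. All terms of \eqref{LEI} keep their values when we rescale $h_j$ to $1$. After this rescaling, $I_j$ and $\Phi$ are as in Section 3.3. We denote the corresponding flux $\mathcal F(\rho_j)$ by $\mathcal F_j$.

\emph{Step 1: one time interval.} Suppose that $h_j$ is controlled and $\rho_j\ge K^{1/3-\eta}$. We claim that the right side of \eqref{LEI}, taken over any interval $I'\subset I_j$, is at most
\begin{equation}\label{block}
\int_{I'}\int|\nabla u|^2\phi+K^{2/3+C\epsilon}+C\mathcal F_j.
\end{equation}
Rescale $h_j$ to $1$, so that $\rho_j/2\le R(t)\le\rho_j$. Since $R$ is nonincreasing, the time derivative of the cutoff is nonpositive and may be dropped. On $\{|z|\ge\ell\}$ we have $\Phi+|\partial_z\Phi|\lesssim\exp(-\ell^2/8)$. By \eqref{cc} and \eqref{crude}, this region contributes at most $1$.

On $\{|z|<\ell\}$ we use
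\begin{equation*}
(\partial_t+\Delta)\phi\le C\rho_j^{-2},\qquad |u\cdot\nabla\phi|\lesssim|w|+\rho_j^{-1}|v|\Phi.
\end{equation*}
The quadratic term is $\la K\rho_j^{-2}\le K^{2/3}$. By \eqref{cc} and \eqref{w}, the terms with $\pi_1$ are $\la K^{-1/2}(L+K^{1/2})\le K^{2/3}$. The remaining terms with $v$ give $C\mathcal F_j$.

This leaves the vertical flux $\iint e|w|$. Up to a negligible term and a factor $K^{3\epsilon}$, it is bounded by $\iint e/|x|$. Outside $B_1$, we sum \eqref{morrey} over dyadic $1\le\mu\le4L$ and obtain
\begin{equation*}
\la\sum_\mu\mu^{-1}\cdot\mu K^{2/3}\la K^{2/3}.
\end{equation*}
Inside $B_1$, we use that $\pi_0-\pi^{(2)}$ is harmonic in $B_2$. At each time,
\begin{align*}
\int_{B_1}\frac e{|x|}\lesssim\|e\|_{L^2(B_1)}&\lesssim\|u\|_{L^4(B_2)}^2+\|e\|_{L^1(B_2)}\\
&\lesssim\|e\|_{L^1(B_2)}^{1/4}\|\nabla u\|_{L^2(B_2)}^{3/2}+\|e\|_{L^1(B_2)}.
\end{align*}
Since $\phi\gtrsim1$ on $B_2$, Young's inequality and \eqref{morrey} give \eqref{block}.

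\emph{Step 2: the wide cutoff.} Take $R_*=\infty$. Then $\rho_j=L$, and $\mathcal F_j\la K^{2/3}$ by \eqref{farflux}. Sum \eqref{block} over $j$. For a.e. $t_1\in I_{n-1}$ and $t_2\in(-h^2,0)$,
\begin{equation}\label{wide}
\int|u|^2\phi(t_2)+\int_{t_1}^{t_2}\!\!\int|\nabla u|^2\phi\le\int|u|^2\phi(t_1)+K^{1-\eta+C\epsilon}.
\end{equation}
As $\phi(\cdot,t_1)\le2/h_{n-1}$, this and \eqref{Fphi} prove \eqref{short}.

Now let $n=J$. By \eqref{cb} at the scale $h_{J-1}$ and the Gaussian decay of $\Phi$, we have $\int|u|^2\phi(t_1)\lesssim K$. Let $\mathcal D_j$ be the quantity $\mathcal D$ of Proposition \ref{Pflux} at the scale $h_j$. Then \eqref{wide} gives $\sum_{j\le J-2}\mathcal D_j\la K$. Put $d=\lceil\log_2K\rceil$. By the pigeonhole principle, there is an index $k$ with $d\le k\le J-2$ and
\begin{equation}\label{good}
\sum_{j=k-d}^k\mathcal D_j\la dK/J\la K^{2/3+\eta}.
\end{equation}

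\emph{Step 3: the narrow cutoff.} Take $R_*=K^{1/3-\eta}h_k$, which exceeds $2Lh$. For $j\le k$ we have $\rho_j=\min\{L,2^{k-j}K^{1/3-\eta}\}$. If $\rho_j\ge K^{5/6}$, then \eqref{farflux} applies. Otherwise $j\ge k-d$, and Proposition \ref{Pflux} applies by \eqref{good}. Consequently
\begin{equation*}
\sum_{j\le k}\big(K^{2/3}+\mathcal F_j\big)\la JK^{2/3}+(d+1)K^{1-\eta}\la K^{1-\eta}.
\end{equation*}
By \eqref{morrey} at the scale $h_k$ and the Gaussian decay of $\Phi$, we have
\begin{equation*}
\int|u|^2\phi(t_1)\la\rho_kK^{2/3}=K^{1-\eta}
\end{equation*}
for all $t_1$ in a subset of $I_k$ of positive measure. We start \eqref{LEI} at such a time and sum \eqref{block}. Then \eqref{Fphi} gives \eqref{long}.
\end{proof}

\subsection{Induction on scales}

We now fix $\epsilon$ so small that the last term of \eqref{short} is at most $K^{1-\eta/2}$, and \eqref{long} reads $F_K(h)\le K^{1-\eta/2}$. This determines $p_0$, and $K_0$ becomes an absolute constant.

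A scale $h$ is controlled if, for some $s_1\in[64Lh,1]$,
\begin{equation}\label{test}
m(8Lh)\le K^\epsilon,\qquad \sup_{8h\le s\le s_1}F_K(s)\le\frac K8,\qquad h^{2/3}s_1^{-3}\A(1)\le K^{-3/5}.
\end{equation}
Indeed, \eqref{cb} follows from $E(8Lh,s)\le8F_K(8s)$ for $h\le s\le8Lh$. For \eqref{cc}, note that $E(s,s)\le F_K(s)$, and apply Lemma \ref{Lpres} with $r=8Lh$ and $\theta=Hh$. Rescaling multiplies the norm by $h^{2/3}$, so the left side of \eqref{cc} is
\begin{equation*}
\lesssim H^{4/3}L^{-2}K+K^{-3/5}\lesssim K^{-5/9+2\epsilon},
\end{equation*}
which suffices.

Lemma \ref{Lpres} also shows that if $4r\le s_1\le1$ and $F_K\le K$ on $[r,s_1]$, then
\begin{equation}\label{AF}
\A(r)\lesssim E(2r,2r)+r^{2/3}\|\pi-\pi^{(2r)}\|_{L^{3/2}(-r^2,0;L^\infty(B_r))}\lesssim K+r^{2/3}s_1^{-3}\A(1).
\end{equation}

\emph{Proof of \eqref{main1}.} Let $M=1+\A(1)+\sup_{r\le s\le1}m(s)$, which we may assume finite. Set $K=K_0M^{4/\epsilon}$ and $h_*=K^{-1+\epsilon/2}$. We claim that
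\begin{equation}\label{claim}
F_K(h)\le K/8\qquad\text{for }r\le h\le1.
\end{equation}
For $h\ge h_*/4$, we have $F_K(h)\le\A(1)/h\le4K^{1-\epsilon/4}$, which suffices.

Let $r\le h<h_*/4$, and suppose that \eqref{claim} holds on $[2h,1]$. Every scale in $[h,h_*]$ satisfies \eqref{test} with $s_1=1$, and so is controlled. If $2^Jh\le h_*$, then \eqref{long} gives \eqref{claim} at $h$. Otherwise choose $n$ with $h_*/2<2^nh\le h_*$. Then $2\le n<J$, and \eqref{short} gives $F_K(h)\lesssim K^{1-\epsilon/4}+K^{1-\eta/2}$. This again yields \eqref{claim} if $K_0$ is large.

Thus \eqref{claim} follows by induction over dyadic ranges of $h$. Now \eqref{AF} gives \eqref{main1} for $r\le\frac14$, and the case $r>\frac14$ is trivial.

\emph{Proof of \eqref{main2}.} We prove the following uniform statement, which implies \eqref{main2} after a rescaling. If $M\ge1$ and $m\le M$ on $(0,1]$, then
\begin{equation}\label{uniform}
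\A(r)\lesssim M^{1/\epsilon}\qquad\text{for }0<r\le r_0,
\end{equation}
where $r_0>0$ depends only on $M$ and on an upper bound for $\A(1)$.

Call $K$ \emph{admissible} if $F_K\le K/8$ on some interval $(0,s_1]$. By \eqref{claim}, an admissible $K$ exists. Suppose that $K$ is admissible and $K\ge K_0M^{1/\epsilon}$. Then every sufficiently small scale satisfies \eqref{test}. By \eqref{long},
\begin{equation*}
F_{K/2}(h)\le F_K(h)\le K^{1-\eta/2}\le K/16
\end{equation*}
for all small $h$, so $K/2$ is admissible. After finitely many halvings we reach an admissible $K<K_0M^{1/\epsilon}$. The number of halvings and the successive values of $s_1$ depend only on $M$ and on the bound for $\A(1)$. Hence \eqref{AF} gives \eqref{uniform}. This completes the proof of Theorem \ref{T1}.

\section{Proofs of Theorems \ref{T2}, \ref{T3} and \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that $\limsup_{r\to0}m(r)\le M$. By \eqref{main2}, $\A(r)\le N$ for all small $r$, where $N$ depends only on $M$. Apply Lemma \ref{Lreg} to $u_r$ with $f=0$. The origin is then regular as soon as $r^{-4}\int_{Q_r}|w|\le\delta(N)$ for one such $r$. This proves the second assertion.

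By H\"older's inequality, $r^{-4}\int_{Q_r}|w|\lesssim m(r)$. Taking $M=1$ and $\varepsilon_0$ small gives the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $\alpha\le1$ and $p,q\ge p_0$, H\"older's inequality gives
\begin{equation*}
m(r)\lesssim r^{1-\alpha-\frac2q-\frac3p}\big\||x|^\alpha w\big\|_{L^q_tL^p_x(Q_r)}=\big\||x|^\alpha w\big\|_{L^q_tL^p_x(Q_r)}.
\end{equation*}
The right side tends to $0$ because $q<\infty$. Theorem \ref{T2} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Here $m\le M$. Under the Serrin condition on $w$, we also have $r^{-4}\int_{Q_r}|w|\lesssim\|w\|_{L^q_tL^p_x(Q_r)}\to0$. So part (2) follows from Theorem \ref{T2}.

For part (1), note that the bound $|w|\le M/|x|$ is invariant under time translation. By \eqref{uniform}, there is $r_1>0$ such that the quantity $\A(r)$ centered at $(0,t_0)$ is at most $C(M)$ for all $r\le r_1$ and $-\frac12<t_0\le0$.

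Let $0<|x_0|\le r_1/2$, and consider the backward cylinder with vertex $(x_0,t_0)$ and radius $\rho=|x_0|/2$. It lies in the cylinder with vertex $(0,t_0)$ and radius $4\rho$. So its scaled energy is at most $C(M)$, and $|w|\le M/\rho$ on it. Lemma \ref{Lreg} with $g=0$ gives $|u|\le C(M)/|x_0|$ on the backward cylinder with the same vertex and radius $\delta(M)\rho$. These cylinders cover $Q_r\setminus\{x=0\}$ for small $r$, which proves the first bound.

Suppose now that $|w|\le M/(|x|+\sqrt{-t})$. It remains to treat the points with $|x_0|\le\sqrt{-t_0}\le r_1/2$. For these, we repeat the argument with $\rho=\sqrt{-t_0}$.
\end{proof}

\section{Further Discussion}

The weight $|x|$ is used in three ways. It makes $u_3$ small in the comparison layer, it bounds the right side of \eqref{virial}, and it turns the spreading of energy into a small vertical flux. Under the unweighted condition \eqref{serrin} for $u_3$, the component may concentrate at different places at different times, and our estimates do not close. That problem remains open, as does the case $|u_3|\le\varepsilon_0/\sqrt{-t}$. We have not tried to optimize $p_0$.

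It is also natural to ask for the analogous theorems for two components in four dimensions, the setting of \cite{Y}. Several steps above, notably Propositions \ref{Pvort} and \ref{Pflux}, rely on three-dimensional Sobolev exponents, and we make no claim in that case.

\end{document}
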